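\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fqm}{\mathbb{F}_{q^m}}
\newcommand{\Zm}{\mathbb{Z}/m\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\A}{\mathbf{A}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\title{Symmetric Constant Rank Weight Codes and a Classification of Semifield Flocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

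\begin{document}

\maketitle

\begin{abstract}
Using $q$-systems, we classify the largest $\Fq$-linear codes of symmetric $2\times 2$ matrices over $\Fqm$ with constant rank weight two, for every odd $q\geq 5$ and every $m$. Earlier results for general $m$ required $q$ to grow quadratically with $m$, and the statement is false for $q=3$. In every characteristic other than $3$, this completes the classification of rank two commutative semifields, of semifield flocks of the quadratic cone and of translation ovoids of the quadric $Q(4,q)$.
\end{abstract}

\section{Introduction}\label{sec:1}
In \cite{Ran20}, Randrianarisoa described linear rank metric codes by $q$-systems, the vector spaces underlying linear sets, and used them to classify the $\Fqm$-linear codes of constant rank weight. He proposed to carry this approach over to spaces of matrices in the sense of Delsarte \cite{Del78}. There the constant weight problem contains a classical one: an $n$-dimensional space of $n\times n$ matrices of constant rank $n$ is the same thing as a semifield. A classification of all semifields seems out of reach, and new examples have recently appeared even in prime dimension over large fields \cite{NZ26}.

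For one class, however, very few examples are known and a classification has been sought since the work of Cohen and Ganley in 1982 \cite{CG82}. It consists of the $2m$-dimensional $\Fq$-spaces of symmetric $2\times 2$ matrices over $\Fqm$ of constant rank two. These codes are equivalent to commutative semifields of dimension at most two over their middle nucleus, to semifield flocks of a quadratic cone, and to translation ovoids of $Q(4,q^m)$. We refer to \cite{BL02} for a survey.

For even $q$, Cohen and Ganley showed that the semifield is a field. For odd $q$, the known examples are the fields, the semifields of Dickson \cite{Dic06}, and two further ones with $q=3$: the family of \cite{CG82} and the sporadic example of Penttila and Williams \cite{PW00}. The problem is to decide whether there are others. The closest earlier result is due to Ball, Blokhuis and Lavrauw \cite{BBL03}. Using Weil's bound, they proved that only fields and Dickson semifields occur when
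\[
q\geq 4m^2-8m+2.
\]
For prime $q$, Lavrauw \cite{Lav06} lowered this to about $2m^2$. The cases $m=3$ and $m=4$ were completed with the help of computers in \cite{BTV98} and \cite{LR19}. In a fixed odd characteristic, these results leave all but finitely many $m$ open.

We prove the same conclusion \textbf{for every odd $q\geq 5$ and every $m$} (Theorem \ref{thm:main} and Corollaries \ref{cor:semifield} and \ref{cor:flock}). This solves the problem in every characteristic $p\geq 5$. The bound on $q$ is best possible. We do not classify the examples with $q=3$.

The translation into linear sets of internal points of a conic is standard \cite{BL02,BBL03}, and the case where the linear set lies on a line is due to Thas \cite{Tha87}. The new part is the proof that the linear set cannot span the plane. It uses two auxiliary polynomials which are divisible by a Moore determinant, the second having too small a degree to be non-zero. The general idea of such polynomials goes back to Stepanov \cite{Ste69} and to St\"ohr and Voloch \cite{SV86}. Our first polynomial was suggested by the addition law on a curve of genus one, as in Manin's proof of the Hasse bound \cite{Man56}. No bound on numbers of points is used.

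Section \ref{sec:2} attaches a $q$-system of quadratic polynomials to a code. Section \ref{sec:3} studies the conjugates of the discriminant on this $q$-system. Section \ref{sec:4} contains the main step, a differential identity obtained from the Moore determinant. In Section \ref{sec:5} we turn this identity into a statement in independent variables. The classification is proved in Section \ref{sec:6}, and Section \ref{sec:7} gives its geometric forms.

The following notation is used throughout.
\begin{itemize}
\item $q$ is an odd prime power and $K$ is an algebraic closure of $\Fq$.
\item $\Tr$ is the trace from $\Fqm$ to $\Fq$.
\item $\Pol\cong\Fqm^3$ is the space of polynomials of degree at most $2$ in $\Fqm[X]$.
\item $\disc(aX^2+bX+c)=b^2-4ac$.
\item For $f\in\Pol$ and $i\in\Zm$, $f^{(i)}$ is obtained by raising the coefficients of $f$ to the power $q^i$.
\item $\ord_x$ is the order of vanishing at $x$, and a prime denotes a derivative.
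\end{itemize}

\section{Symmetric codes and $q$-systems}\label{sec:2}
Let $\C$ be an $\Fq$-space of symmetric $2\times2$ matrices over $\Fqm$ whose non-zero elements have rank $2$. A codeword is determined by its first row, so $\dim_{\Fq}\C\leq 2m$.

\begin{defn}[Optimal symmetric code]
We call $\C$ an \emph{optimal symmetric code} if $\dim_{\Fq}\C=2m$. Two such codes are \emph{equivalent} if one is the image of the other under a map $\A\mapsto\lambda\mathbf{P}\A\mathbf{P}^T$ with $\lambda\in\Fqm^*$ and $\mathbf{P}\in GL_2(\Fqm)$.
\end{defn}

Composing the bilinear forms in $\C$ with $\Tr$ gives a code of $2m\times 2m$ matrices over $\Fq$ in the sense of Delsarte. It has constant rank weight $2m$ and it meets the Singleton bound.

\begin{defn}[Flock space]
A \emph{flock space} is an $m$-dimensional $\Fq$-subspace $U$ of $\Pol$ all of whose non-zero elements are irreducible of degree $2$. In other words, $\disc f$ is a non-square in $\Fqm$ for all non-zero $f\in U$. Two flock spaces are \emph{equivalent} if one is the image of the other under a map
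\[
f\mapsto \lambda(\gamma X+\delta)^2f\left(\frac{\alpha X+\beta}{\gamma X+\delta}\right)
\]
with coefficients in $\Fqm$ and $\lambda(\alpha\delta-\beta\gamma)\neq0$.
\end{defn}

We pair symmetric matrices with $\Pol$ by
\[
\left(\begin{bmatrix}u&v\\v&w\end{bmatrix},\ aX^2+bX+c\right)\mapsto \Tr(au+bv+cw).
\]
The next proposition is the known duality between translation ovoids and semifield flocks \cite{Lun97,Tha97}.

\begin{pro}\label{pro:dual}
The map $\C\mapsto\C^\perp$ is a bijection from optimal symmetric codes to flock spaces, and it respects equivalence.
\end{pro}
\begin{proof}
Let $\C$ be any $2m$-dimensional $\Fq$-space of symmetric matrices. Then $U=\C^\perp$ has dimension $m$. The symmetric matrices of rank one are the non-zero multiples of
\[
\A_t=\begin{bmatrix}t^2&t\\t&1\end{bmatrix}\quad(t\in\Fqm),\qquad
\A_\infty=\begin{bmatrix}1&0\\0&0\end{bmatrix}.
\]
The pairing of $\lambda\A_t$ with $f$ is $\Tr(\lambda f(t))$, where $f(\infty)$ means the coefficient of $X^2$. So $\C$ contains no non-zero multiple of $\A_t$ exactly when evaluation at $t$ maps $U$ onto $\Fqm$, that is, when it is injective on $U$. This holds for all $t$ exactly when $U$ is a flock space. The two groups of equivalences are adjoint to each other.
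\end{proof}

For a non-square $\eta\in\Fqm$ and $\sigma\in\mathrm{Gal}(\Fqm/\Fq)$, we have the flock space and the code
\[
U_{\eta,\sigma}=\{xX^2-\eta x^\sigma\colon x\in\Fqm\},\qquad
\KK_{\eta,\sigma}=\left\{\begin{bmatrix}u&v\\v&\eta u^\sigma\end{bmatrix}\colon u,v\in\Fqm\right\}.
\]
They are related by $U_{\eta,\sigma}^\perp=\KK_{\eta^{-1},\sigma}$. Note that $U_{\eta,\sigma}$ lies in a hyperplane of $\Pol$. A flock space lying in no hyperplane is a $q$-system with parameters $[m,3]$ in the sense of \cite{Ran20}. Our main task is to exclude these $q$-systems.

\begin{rem}\label{rem:three}
They do exist for $q=3$ and all $m\geq3$. The example of Cohen and Ganley consists of the polynomials $xX^2+x^3X-\eta x-\eta^{-1}x^9$, which have discriminant $\eta^{-1}(x^5-\eta x)^2$.
\end{rem}

\section{Properties of the conjugate discriminants}\label{sec:3}
In Sections \ref{sec:3}--\ref{sec:5}, we assume that \textbf{$U$ is a flock space which spans $\Pol$ over $\Fqm$}, and that $\Fq$ is the largest subfield of $\Fqm$ over which $U$ is a vector space. In particular $m\geq3$.

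Fix an $\Fq$-basis $f_1,\dots,f_m$ of $U$. For $i\in\Zm$ and a vector $\vv=(v_1,\dots,v_m)$ over a field containing $\Fqm$, put
\[
\f_i=\left(f_1^{(i)},\dots,f_m^{(i)}\right),\qquad
\pi_i(\vv)=\sum_{k=1}^m v_kf_k^{(i)},\qquad
D_i(\vv)=\disc\pi_i(\vv).
\]
Each linear map $\pi_i$ has rank $3$. Therefore $D_i$ is a quadratic form of rank $3$ with radical $\ker\pi_i$, and it is irreducible over $K$. Its coefficients are the $q^i$-th powers of those of $D_0$.

Taking the coefficient of $X^2$ is a bijection $U\to\Fqm$. Hence the leading coefficients $\alpha_k$ of the $f_k$ form an $\Fq$-basis of $\Fqm$, and the Moore matrix $(\alpha_k^{q^i})$ is invertible.

\begin{lem}\label{lem:codim}
If $I$ is a non-empty proper subset of $\Zm$, then $\bigcap_{i\in I}\ker\pi_i$ has codimension greater than $|I|$ in $K^m$.
\end{lem}
\begin{proof}
Write $U=\{xX^2+g(x)X+h(x)\colon x\in\Fqm\}$, where $g(x)=\sum_j g_jx^{q^j}$ and $h(x)=\sum_j h_jx^{q^j}$. The forms $x_i=\sum_k\alpha_k^{q^i}v_k$ are coordinates on $K^m$, and
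\[
\pi_i(\vv)=x_iX^2+\Big(\sum_j g_j^{q^i}x_{i+j}\Big)X+\sum_j h_j^{q^i}x_{i+j}.
\]
Suppose that the codimension is at most $|I|$. Then all coefficients of the $\pi_i$ with $i\in I$ lie in the span of the $x_i$ with $i\in I$. So $I+j\subseteq I$ whenever $(g_j,h_j)\neq(0,0)$. These $j$ generate $\Zm$, since otherwise $g$ and $h$ would be linear over a larger subfield. Thus $I=\Zm$, a contradiction.
\end{proof}

\begin{lem}\label{lem:distinct}
No two of the forms $D_i$, $i\in\Zm$, are proportional.
\end{lem}
\begin{proof}
Write $D_0=\delta D$, where $\delta$ is a non-zero coefficient of $D_0$. If two of the forms are proportional, then $D$ has its coefficients in a proper subfield $\F_{q^j}$ of $\Fqm$.

If $j=1$, then $D$ has a non-trivial zero in $\Fq^m$, because $m\geq 3$. This gives a non-zero $f\in U$ with $\disc f=0$, which is impossible.

If $j>1$, then the maps $\pi_0,\pi_j,\pi_{2j},\dots$ have the same kernel, of codimension $3$. Lemma \ref{lem:codim} gives $m/j<3$, so $m=2j$ and every element of $\F_{q^j}$ is a square in $\Fqm$. Modulo its radical, $D_0$ is isometric over $\Fqm$ to $b^2-4ac$, which has determinant $-4$. Modulo its radical, $D$ is a non-degenerate ternary form over $\F_{q^j}$. Comparing determinants shows that $\delta^3$ is a square. So $D_0=\delta D$ takes only square values on $\Fq^m$, which is again impossible.
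\end{proof}

Let $t_0,\dots,t_{m-2}$ be independent variables. We define $\z=(z_1,\dots,z_m)$ to be the vector of signed minors such that, for every row vector $\vv$,
\begin{equation}\label{eq:z}
\sum_k v_kz_k=\det\big(\f_0(t_0);\ \f_1(t_1);\ \dots;\ \f_{m-2}(t_{m-2});\ \vv\big).
\end{equation}
Here the semicolons separate the rows. Each $z_k$ has degree at most $2$ in each variable. For $0\leq i\leq m-2$, the polynomial $\pi_i(\z)$ has the root $X=t_i$. We let $S_i$ be the value at $X=t_i$ of its derivative with respect to $X$, so that
\begin{equation}\label{eq:square}
D_i(\z)=S_i^2\qquad(0\leq i\leq m-2).
\end{equation}
The polynomial $S_i$ is the determinant \eqref{eq:z} with $\vv=\f_i'(t_i)$. It also has degree at most $2$ in each variable, because the Wronskian of two quadratic polynomials has degree at most $2$.

\begin{lem}\label{lem:generic}
No non-zero homogeneous polynomial over $K$ vanishes at $\z$. In particular, every $S_i$ is non-zero. Moreover, if $E=K(z_2/z_1,\dots,z_m/z_1)$, then
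\[
K(t_0,\dots,t_{m-2})=E(S_0/z_1,\dots,S_{m-2}/z_1).
\]
\end{lem}
\begin{proof}
The coefficient of $(t_0\cdots t_{m-2})^2$ in $\z$ is a vector of cofactors of the matrix $(\alpha_k^{q^i})$, so $\z\neq\mathbf{0}$. Let $E$ be generated over $K$ by the ratios of the non-zero coordinates of $\z$, and let $e$ be its transcendence degree. Let $I$ be the set of those $i\in\{0,\dots,m-2\}$ with $\pi_i(\z)=0$.

For $i\notin I$, the root $t_i$ of $\pi_i(\z)$ is algebraic over $E$. So $m-1\leq e+|I|$. If $I$ were non-empty, Lemma \ref{lem:codim} would give $e<m-1-|I|$. Hence $I$ is empty and $e=m-1$, which is the first statement.

It follows that $D_i(\z)\neq 0$ and that the coefficient of $X^2$ in $\pi_i(\z)$ is non-zero. The quadratic formula now gives $t_i\in E(S_i/z_1)$.
\end{proof}

\begin{rem}\label{rem:subst}
Suppose that a non-zero polynomial has degree less than $q$ in each $t_i$. It remains non-zero when some or all of the $t_i$ are replaced by $t^{q^i}$, where $t$ is a new variable, because distinct monomials stay distinct. This applies to the $z_k$ and to the $S_i$.
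\end{rem}

\section{The Moore determinant}\label{sec:4}
In this section we substitute $t_i=t^{q^i}$ for all $i$, so that the $z_k$ and the $S_i$ become elements of $K[t]$. We put
\[
\theta=1+q+\dots+q^{m-2},\qquad T=t^{q^{m-1}},\qquad S=S_0,\qquad V=S_{m-2}.
\]
Writing $\pi_{m-1}(\z)=AX^2+BX+C$, we also put
\[
M=AT^2+BT+C,\qquad N=2AT+B,\qquad \Delta=B^2-4AC=N^2-4AM.
\]
The polynomials $A,B,C,S,V$ have degree at most $2\theta$, and $\deg\Delta\leq4\theta$. A change of the basis of $U$ multiplies $A,B,C,S,V$ by one common element of $\Fq^*$.

Since $f_k^{(i)}(t^{q^i})=f_k(t)^{q^i}$, Equation \eqref{eq:z} shows that $M$ is the Moore determinant of $f_1(t),\dots,f_m(t)$. By Moore's formula, $M$ is, up to a non-zero constant, the product of the $f(t)$, with one $f$ taken from each one-dimensional $\Fq$-subspace of $U$. Thus
\begin{equation}\label{eq:degM}
\deg M=2\theta+2q^{m-1}=2q\theta+2.
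\end{equation}
This forces $\deg A=2\theta$, and therefore
\begin{equation}\label{eq:degN}
\deg N=2\theta+q^{m-1}.
\end{equation}

Let $x\in K$ be a root of $M$. The elements of $U$ vanishing at $x$ are the $\Fqm$-multiples in $U$ of a single irreducible quadratic $f\in U$. They form an $\Fq$-space, whose dimension $w$ we call the \emph{weight} of $x$. It is the weight of the point $\langle f\rangle$ in the linear set of $U$. We have $\ord_xM=(q^w-1)/(q-1)$.

\begin{lem}\label{lem:roots}
Let $x$ be a root of $M$ of weight $w$, and let $\epsilon=(-1)^{m-1}$.
\begin{enumerate}
\item If $w=1$, then $N$ and $V$ do not vanish at $x$, and the values at $x$ satisfy
\[
\Delta=N^2,\qquad \Delta^{(q+1)/2}=-SV^q,\qquad NM'=\epsilon SV^q.
\]
\item If $w\geq2$ and $n=1+q+\dots+q^{w-2}$, then $\ord_xM=qn+1$ and
\[
\ord_xN\geq n,\qquad\ord_xV\geq n,\qquad\ord_x\Delta\geq2n,\qquad\ord_xS\geq qn.
\]
\end{enumerate}
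\end{lem}
\begin{proof}
The statements are not affected by a change of basis. So we may assume that $f_k=\lambda_kf$ for $k\leq w$, with $\lambda_k\in\Fqm^*$ and $\lambda_1=1$.

Suppose that $w=1$. Then $f_1(x)=0$, while $f_2(x),\dots,f_m(x)$ are linearly independent over $\Fq$. Hence $\z(x)=(c,0,\dots,0)$ with $c\neq0$, and $\pi_i(\z(x))=cf^{(i)}$. Put $d=f'(x)\neq0$. At $x$ we obtain
\[
S=cd,\qquad V=cd^{q^{m-2}},\qquad N=cd^{q^{m-1}},\qquad\Delta=N^2.
\]
Since $d^2=\disc f$ is a non-square in $\Fqm$, we have $d^{q^m}=-d$. Therefore
\[
\Delta^{(q+1)/2}=N^{q+1}=-c^{q+1}d^{1+q^{m-1}}=-SV^q.
\]
Expanding the Moore determinant along its first row gives the polynomial identity $M=\epsilon\sum_kf_k(t)z_k^q$. So $M'(x)=\epsilon c^qd$, which gives the last equality.

Suppose now that $w\geq2$. In the first $w$ columns of \eqref{eq:z}, the entries of the row $\f_i(t^{q^i})$ vanish at $x$ to order $q^i$. Every minor $z_k$ involves at least $w-1$ of these columns, so $\ord_xz_k\geq n$. This gives the bounds for $N$, $V$ and $\Delta$.

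Finally, $S$ is the determinant \eqref{eq:z} with last row $\f_0'(t)$. We take its Laplace expansion along the first $w$ columns. On these columns, the rows $\f_0(t)$ and $\f_0'(t)$ are both multiples of $(\lambda_1,\dots,\lambda_w)$. A non-zero $w\times w$ minor therefore uses at least $w-1$ of the rows $\f_i(t^{q^i})$ with $i\geq1$. Its order is at least $q+\dots+q^{w-1}=qn$.
\end{proof}

We can now prove the identity on which the classification rests.

\begin{pro}\label{pro:identity}
If $q\geq5$, then $2\Delta S'=S\Delta'$ in $K[t]$.
\end{pro}
\begin{proof}
Put $\Lambda=2\Delta S'-S\Delta'$. Our first auxiliary polynomial is
\[
\Phi=\Delta^{(q+1)/2}+SV^q.
\]
By Lemma \ref{lem:roots}, it vanishes at the roots of $M$ of weight one. At any other root, its order is at least $(q+1)n\geq qn+1$. So $\Phi=RM$ for some $R\in K[t]$. Since $\deg\Phi\leq2(q+1)\theta$, Equation \eqref{eq:degM} gives
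\[
\deg R\leq2\theta-2.
\]
At a root of weight at least two, we have $\ord_xR\geq n-1$.

Our second auxiliary polynomial is
\[
\Psi=2\epsilon RSN-\Lambda.
\]
We claim that it is also divisible by $M$. Let $x$ be a root of weight one. We differentiate $\Phi=RM$, noting that $(V^q)'=0$ and that $(q+1)/2=1/2$ in $K$. Using Lemma \ref{lem:roots}, we find that at $x$
\[
\frac{\epsilon RSV^q}{N}=RM'=\frac{\Delta'}{2\Delta}\,\Delta^{(q+1)/2}+S'V^q=\frac{V^q\Lambda}{2N^2}.
\]
Hence $\Psi(x)=0$. At a root of weight at least two, both $RSN$ and $\Lambda$ have order at least $qn+2n-1\geq qn+1$. This proves the claim.

As $q\geq5$, we have $q^{m-1}=(q-1)\theta+1\geq4\theta+1$. By Equations \eqref{eq:degM} and \eqref{eq:degN},
\[
\deg(RSN)\leq6\theta-2+q^{m-1}<\deg M,\qquad
\deg\Lambda<6\theta<\deg N<\deg M.
\]
So $\deg\Psi<\deg M$, and therefore $\Psi=0$. Then $N$ divides $\Lambda$. Since $\deg\Lambda<\deg N$, we get $\Lambda=0$.
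\end{proof}

\section{Independent variables}\label{sec:5}
We now undo the substitution $t_i=t^{q^i}$. The identity of Proposition \ref{pro:identity} can have degree $6$ in a variable $t_i$, so Remark \ref{rem:subst} is not enough when $q=5$. The following lemma works for all $q\geq5$.

\begin{lem}\label{lem:free}
Let $L$ be a field of odd characteristic and let $\xi$ be purely inseparable of degree $q\geq5$ over $L$. Let $Q_0,Q_1$ be ternary quadratic forms over $L$. Let $\ell_X$ be a ternary linear form whose coefficients are polynomials of degree at most $2$ in $L[X]$, with $\ell_\xi\neq0$. If $Q_0$ and $Q_1$ are linearly dependent on $\ker\ell_\xi$, then they are linearly dependent on $\ker\ell_X\subset L(X)^3$.
\end{lem}
\begin{proof}
We begin with an observation. If $L\subseteq L'\subsetneq L(\xi)$, then $\xi$ has degree at least $3$ over $L'$. So every linear equation over $L'$ satisfied by the coefficients of $\ell_\xi$ is satisfied by those of $\ell_X$.

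We may assume that $Q_0$ and $Q_1$ are linearly independent. After exchanging them if necessary, $\ell_\xi$ divides the non-zero form $Q_0-\kappa Q_1$ for some $\kappa\in L(\xi)$. In particular, $\det(Q_0-\kappa Q_1)=0$.

Suppose first that the polynomial $\det(Q_0-YQ_1)\in L[Y]$ is non-zero. Then $L'=L(\kappa)$ has degree at most $3$ over $L$, so $L'\neq L(\xi)$. Up to scalars, the linear factors of $Q_0-\kappa Q_1$ are defined over a separable extension of $L'$. Since $L(\xi)/L'$ is purely inseparable, $\ell_\xi$ is a multiple of a linear form over $L'$. By the observation, $\ell_X$ is a multiple of the same form. So $\ell_X$ divides $Q_0-\kappa Q_1$, as required.

Otherwise $Q_0$ and $Q_1$ span a pencil of singular conics. It is classical that such a pencil has a common singular point or a common line, and both are defined over $L$. In the first case, $\ell_\xi$ vanishes at the singular point, and hence so does $\ell_X$. On $\ker\ell_X$, both forms then factor through the same one-dimensional quotient, so they are dependent.

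In the second case, $Q_0=\mu\mu_0$ and $Q_1=\mu\mu_1$ with linear forms over $L$. Then $\ell_\xi$ is a multiple of $\mu$ or lies in the span of $\mu_0$ and $\mu_1$. The same is true for $\ell_X$, which therefore divides a non-trivial linear combination of $Q_0$ and $Q_1$.
\end{proof}

\begin{pro}\label{pro:dependent}
Let $q\geq5$ and let $t_1,\dots,t_{m-2}$ be independent variables. Then $D_0$ and $D_{m-1}$ are linearly dependent on the two-dimensional space
\[
W=\{\vv\colon\pi_i(\vv)(t_i)=0\text{ for }1\leq i\leq m-2\}.
\]
\end{pro}
\begin{proof}
For $1\leq j\leq m-1$, define $W_j$ in the same way as $W$, but with $t_i$ replaced by $t^{q^i}$ for all $i\geq j$. By Remark \ref{rem:subst}, $\z$ remains non-zero under this substitution. So the $m-2$ equations remain independent and $\dim W_j=2$. We prove by induction on $j$ that the two forms are dependent on $W_j$. This suffices, since $W_{m-1}=W$.

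For $j=1$, we substitute $t_i=t^{q^i}$ for $i\geq1$ and keep $t_0$ as a variable. Then $\z$ is a vector of $W_1$ depending on $t_0$. The polynomial
\[
2D_{m-1}(\z)\frac{\partial S_0}{\partial t_0}-S_0\frac{\partial D_{m-1}(\z)}{\partial t_0}\in K(t^q)[t_0]
\]
has degree at most $4$, because the terms of degree $5$ cancel. It vanishes at $t_0=t$ by Proposition \ref{pro:identity}, and $t$ has degree $q\geq5$ over $K(t^q)$. So it is zero. Since $D_0(\z)=S_0^2\neq0$, this says that $D_{m-1}(\z)/D_0(\z)$ has derivative zero with respect to $t_0$.

This quotient is the composition of the map $t_0\mapsto\langle\z\rangle$ into the projective line of $W_1$ with the function $D_{m-1}/D_0$ on that line. Both have degree at most $2$, so each is constant or separable. If the first were constant, say equal to $\langle\vv\rangle$, then $\pi_0(\vv)$ would have the transcendental root $t_0$. This would give $\pi_0(\vv)=0$ and $S_0=0$. So it is the function $D_{m-1}/D_0$ which is constant, and the case $j=1$ follows.

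To pass from $j$ to $j+1$, take $L=K(t_1,\dots,t_{j-1},t^{q^{j+1}})$ and $\xi=t^{q^j}$. The equations of $W_j$ with $i\neq j$ define a three-dimensional space over $L$. We apply Lemma \ref{lem:free} on this space to $D_0$, $D_{m-1}$ and $\ell_X(\vv)=\pi_j(\vv)(X)$, and then rename $X$ as $t_j$.
\end{proof}

\section{Constant rank weight codes}\label{sec:6}
We first exclude the $q$-systems which span $\Pol$.

\begin{thm}\label{thm:line}
If $q\geq5$ is odd, then every flock space is contained in an $\Fqm$-hyperplane of $\Pol$.
\end{thm}
\begin{proof}
Suppose that $U$ spans $\Pol$. We replace $\Fq$ by the largest subfield of $\Fqm$ over which $U$ is a vector space. Then $U$ is still a flock space and $q\geq5$ still holds, so Sections \ref{sec:3}--\ref{sec:5} apply.

Take independent variables $t_i$ for all $i\in\Zm$. Let $\varphi$ be the automorphism of $K(t_0,\dots,t_{m-1})$ which acts on $K$ by $c\mapsto c^q$ and sends $t_i$ to $t_{i+1}$. It satisfies $\varphi(D_i(\vv))=D_{i+1}(\varphi(\vv))$. We put
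\[
\z_i=\varphi^{i+1}(\z),\qquad\Delta_i=D_i(\z_i)\qquad(i\in\Zm).
\]
This is well defined because $\z$ has coefficients in $\Fqm$, and $\z_{m-1}=\z$. By Lemma \ref{lem:generic}, $\Delta_i$ is a non-zero polynomial, and it does not involve $t_i$. By Equation \eqref{eq:square}, $D_j(\z_i)$ is a square whenever $j\neq i$.

The vectors $\z_0$ and $\z_{m-1}$ both satisfy the equations of $W$. So Proposition \ref{pro:dependent} gives
\[
\Delta_0\Delta_{m-1}=D_0(\z_0)D_{m-1}(\z_{m-1})=D_0(\z_{m-1})D_{m-1}(\z_0),
\]
which is a square. Applying powers of $\varphi$, we see that every $\Delta_i\Delta_{i+1}$ is a square. Thus all the $\Delta_i$ have the same square-free part. It involves none of the variables, so it is constant. Hence $D_{m-1}(\z)$ is a square in $K[t_0,\dots,t_{m-2}]$.

By Lemma \ref{lem:generic}, the field $K(t_0,\dots,t_{m-2})$ is obtained from $E$ by adjoining square roots of the elements $D_i(\z)/z_1^2$ with $0\leq i\leq m-2$. By Kummer theory, there is a set $I\subseteq\{0,\dots,m-2\}$ such that
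\[
\frac{D_{m-1}(\z)}{z_1^2}\prod_{i\in I}\frac{D_i(\z)}{z_1^2}
\]
is a square in $E$. The generators $z_k/z_1$, $k\geq 2$, of $E$ are algebraically independent. So the form $D_{m-1}\prod_{i\in I}D_i$ is the square of a polynomial. Since the $D_i$ are irreducible, $D_{m-1}$ is proportional to some $D_i$ with $i\in I$. This contradicts Lemma \ref{lem:distinct}.
\end{proof}

\begin{rem}
Under the correspondence of \cite{Ran20}, a $q$-system $U$ spanning $\Pol$ gives the linear code generated by the vectors $\f_0(t)$, $t\in\Fqm\cup\{\infty\}$. So Theorem \ref{thm:line} has the following equivalent form. In an $[m,3]$-linear rank metric code over $\Fqm/\Fq$, with $q\geq5$ odd, no non-degenerate conic of the projective plane of the code consists only of codewords of rank weight $m$.
\end{rem}

The remaining flock spaces were determined by Thas \cite{Tha87}. We include the short deduction from two classical theorems, in which $r$ is an odd prime power.
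\begin{itemize}
\item (Carlitz \cite{Car60}) Suppose that $h\colon\F_r\to\F_r$ fixes $0$ and $1$, and that $(h(x)-h(y))/(x-y)$ is a non-zero square for all $x\neq y$. Then $h$ is a field automorphism.
\item (Blokhuis \cite{Blo84}) Suppose that a subset of $\F_{r^2}$ has $r$ elements, contains $0$ and $1$, and has only squares as differences. Then it is $\F_r$.
\end{itemize}

\begin{thm}[Classification]\label{thm:main}
Let $q\geq5$ be odd and let $m\geq1$.
\begin{enumerate}
\item Every flock space is equivalent to $U_{\eta,\sigma}$ for some non-square $\eta\in\Fqm$ and some $\sigma\in\mathrm{Gal}(\Fqm/\Fq)$.
\item Every $2m$-dimensional $\Fq$-linear code of symmetric $2\times2$ matrices over $\Fqm$ with constant rank weight $2$ is equivalent to
\[
\KK_{\eta,\sigma}=\left\{\begin{bmatrix}u&v\\v&\eta u^\sigma\end{bmatrix}\colon u,v\in\Fqm\right\}
\]
for some such $\eta$ and $\sigma$.
\end{enumerate}
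\end{thm}
\begin{proof}
By Proposition \ref{pro:dual}, it is enough to prove the first statement. Let $H$ be the $\Fqm$-span of a flock space $U$. By Theorem \ref{thm:line}, $\dim H\leq2$. If $\dim H=1$, then $U=H$, and completing the square gives $U_{\eta,\mathrm{id}}$. So let $\dim H=2$, and consider the restriction of $\disc$ to $H$.

If it is degenerate, then $H$ is a tangent line to the conic $\disc=0$. Its elements then have a common root in $\Fqm\cup\{\infty\}$, which is impossible.

If it is anisotropic, we may identify $H$ with $\F_{q^{2m}}$ and $\disc$ with the norm to $\Fqm$. The non-zero elements of $U$ are then non-squares in $\F_{q^{2m}}$. For any non-zero $f\in U$, the theorem of Blokhuis gives $f^{-1}U=\Fqm$. This contradicts $\dim H=2$.

In the remaining case, $H$ is spanned by two elements of discriminant zero. Up to equivalence, they are $X^2$ and $1$. So $U=\{xX^2-h(x)\colon x\in\Fqm\}$, where $h$ is $\Fq$-linear and $h(x)/x$ is a non-square for all $x\neq0$. Put $\eta=h(1)$. By the theorem of Carlitz, $h/\eta$ is an automorphism $\sigma$ of $\Fqm$. It is $\Fq$-linear, so it fixes $\Fq$, and $U=U_{\eta,\sigma}$.
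\end{proof}

By Remark \ref{rem:three}, both statements fail for $q=3$ and every $m\geq3$.

\section{Semifields, flocks and ovoids}\label{sec:7}
A finite commutative semifield has \emph{rank two} if its dimension over its middle nucleus is at most two. For a non-square $\eta$ and an automorphism $\sigma\neq\mathrm{id}$, the \emph{Dickson semifield} is $\Fqm^2$ with the product
\[
(x,y)\circ(u,v)=\big(xv+yu,\ yv+\eta(xu)^\sigma\big).
\]

\begin{cor}\label{cor:semifield}
A rank two commutative semifield whose centre is not $\F_3$ is a field or is isotopic to a Dickson semifield. In particular, this holds in every characteristic other than $3$.
\end{cor}
\begin{proof}
In even characteristic the semifield is a field by \cite{CG82}. So let it have odd order, and suppose that it is not a field. Let $\Fq$, with $q\geq5$, be its centre and let $\Fqm$ be its middle nucleus. By \cite{CG82} (see also \cite{BL02}), its product can be written as
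\[
(x,y)\circ(u,v)=\big(xv+yu+g(xu),\ yv+h(xu)\big),
\]
where $g$ and $h$ are $\Fq$-linear. This is the product of the polynomials $xX+y$ and $uX+v$, taken modulo
\[
U=\{aX^2-g(a)X-h(a)\colon a\in\Fqm\}.
\]
Since there are no zero divisors, $U$ is a flock space. An equivalence of flock spaces is induced, up to a scalar, by a linear change of the two factors, so it gives an isotopy. The space $U_{\eta,\sigma}$ gives a field if $\sigma=\mathrm{id}$ and the Dickson product otherwise. The result follows from Theorem \ref{thm:main}.
\end{proof}

A flock space $U$ defines the planes $aX_0+bX_1+cX_2+X_3=0$ of $PG(3,q^m)$, one for each $aX^2+bX+c\in U$. They partition the cone $X_0X_2=X_1^2$, without its vertex, into conics. The partitions obtained in this way are the \emph{semifield flocks}. Similarly, an optimal symmetric code with entries $u,v,w$ defines the points $(1,u,v,w,v^2-uw)$ of the quadric $X_0X_4+X_1X_3=X_2^2$. Together with $(0,0,0,0,1)$ they form a \emph{translation ovoid}, and every translation ovoid arises in this way, up to a collineation \cite{BTV98,Lun97}.

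The examples of Section \ref{sec:2} with $\sigma=\mathrm{id}$ give the linear flock and the elliptic quadric. Those with $\sigma\neq\mathrm{id}$ give the Kantor--Knuth flocks and the Kantor ovoids. Applying Theorem \ref{thm:main} with $q=p$, we obtain the following.

\begin{cor}\label{cor:flock}
Let $r$ be a power of a prime $p\geq5$.
\begin{enumerate}
\item Every semifield flock of a quadratic cone of $PG(3,r)$ is linear or is a Kantor--Knuth flock.
\item Every translation ovoid of $Q(4,r)$ is an elliptic quadric or a Kantor ovoid.
\end{enumerate}
\end{cor}

\section{Conclusion}
Working with the $q$-system of the dual code, we classified the optimal symmetric $2\times2$ codes of constant rank weight over $\Fqm$, for all odd $q\geq5$ and all $m$. For rank two commutative semifields, only the centre $\F_3$ remains. In that case the polynomial $\Psi$ is still divisible by the Moore determinant, but its degree no longer forces it to vanish. It remains open whether the examples of Cohen--Ganley and of Penttila--Williams are the only exceptions. It would also be interesting to extend the method to $2\times2$ codes which are not symmetric.

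\end{document}
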